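\documentclass[12pt,a4paper]{amsart}

\usepackage[utf8]{inputenc}
\usepackage{enumerate,a4,mathtools,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\opm}{M}
\DeclareMathOperator{\val}{val}
\newcommand{\ve}{\varepsilon}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\Smat}{\mathcal{S}_{\rm mat}}
\newcommand{\Svn}{\mathcal{S}_{\rm vN}}
\newcommand{\Tot}{\mathrm{Tot}}
\newcommand{\free}[1]{\Q\langle #1\rangle}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{repmain}{Theorem \ref{t:main}}
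\newtheorem*{repcor}{Corollary \ref{c:pi2}}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\numberwithin{equation}{section}

\title[Universality of positive trace polynomials]{Universality of positive bivariate trace polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A trace polynomial is a polynomial in noncommuting variables and normalized traces of their products. Its positivity can be tested on symmetric matrices of all sizes, or on tracial von Neumann algebras. This paper shows that, already in two variables, these two notions of positivity are restricted only by convexity and computability. Compact convex sets $K_1\subseteq K_2$ are the sets of parameters at which some rational affine family of trace polynomials is positive on von Neumann algebras and on matrices, respectively, if and only if $K_2$ is effectively closed and $K_1$ is effectively closed relative to the halting problem. In particular, trace positivity is $\Pi^0_2$-complete in two variables and fixed degree. The same is proved for positivity in tensor products of free algebras. This settles two conjectures of Mehta, Slofstra and Zhao. The proofs combine Lin's theorem ${\rm MIP}^{\rm co}={\rm coRE}$ with a quantitative tracial analog of Higman's embedding theorem.
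\end{abstract}

\maketitle

\section{Introduction}

Trace polynomials are built from noncommuting variables $x_1,\dots,x_g$ and symbols $\Tr(w)$, where $w$ is a word in these variables. One can substitute symmetric matrices of any size for the variables and read $\Tr$ as the normalized trace. More generally, one can substitute self-adjoint operators from a tracial von Neumann algebra. This gives two convex cones of positive trace polynomials. In this paper we determine all compact rational affine slices of this pair of cones, and the exact complexity of membership in the smaller one.

For $g=1$ the two cones coincide, and Klep, Pascoe and Vol\v{c}i\v{c} \cite{KPV} described them by a tracial version of Artin's theorem. They pointed out that the multivariate case is poorly understood, one obstacle being the failure of Connes' embedding conjecture \cite{JNVWY,KS}. A concrete way to pose the multivariate problem is to fix a {\it pencil} $f_t=f_0+t_1f_1+\cdots+t_df_d$ of symmetric trace polynomials with rational coefficients, and to ask which of the inequalities $f_t\succeq0$ are true. Let
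\begin{align*}
\Smat(f)&=\{t\in\R^d\colon f_t\succeq0 \text{ on symmetric matrices of all sizes}\},\\
\Svn(f)&=\{t\in\R^d\colon f_t\succeq0 \text{ on all tracial von Neumann algebras}\}.
\end{align*}
For example, take $f_t=\Tr(x^2y^2)+t\Tr(xyxy)$. The identity
$$2f_{\pm1}=\Tr\big((xy\pm yx)^*(xy\pm yx)\big)$$
and evaluations at commuting and anticommuting reflections show that both sets equal $[-1,1]$. For univariate pencils the two sets are always equal and semialgebraic by \cite[Theorem 3.2]{KPV}. Our main result shows that in two variables they can be any pair that computability allows. A subset of $\R^d$ is {\it effectively closed} if an algorithm can list open rational balls whose union is its complement.

\begin{repmain}
The following are equivalent for compact convex sets $K_1\subseteq K_2\subset\R^d$:
\begin{enumerate}[(i)]
\item $K_1=\Svn(f)$ and $K_2=\Smat(f)$ for a pencil $f$ of trace polynomials in any number of variables;
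\item $K_1=\Svn(\Tr f)$ and $K_2=\Smat(\Tr f)$ for a pencil $f$ in $\free{x,y}$;
\item $K_2$ is effectively closed, and $K_1$ is effectively closed relative to the halting problem.
\end{enumerate}
\end{repmain}

Thus there are $f_0,f_1\in\free{x,y}$ such that $\Tr(f_0)+t\Tr(f_1)\ge0$ holds for all matrices precisely when $0\le t\le\pi$, and holds in all tracial von Neumann algebras precisely when $0\le t\le\log2$. The theorem also places operator positivity one level above matrix positivity in the arithmetical hierarchy.

\begin{repcor}
There is a three-dimensional subspace of $\free{x,y}$ on which it is $\Pi^0_2$-complete to decide whether $\Tr(f)\ge0$ holds in all tracial von Neumann algebras.
\end{repcor}

Mehta, Slofstra and Zhao \cite{MSZ} proved that trace positivity is coRE-hard when the number of variables is large and the degree is unbounded. They also proved that positivity in tensor products of free algebras is coRE-hard. They conjectured that both problems are $\Pi^0_2$-complete, and asked for the least number of generators for which this holds in the tracial case. Corollary \ref{c:algebras} and Theorem \ref{t:tensor} prove both conjectures and answer this question. As a consequence, no multivariate Positivstellensatz for tracial von Neumann algebras has finite certificates, even if they may be checked with an oracle for matrix trace inequalities, and even if they are required only for polynomials with trace at least $1$ (Remark \ref{r:cert}).

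The proof has two ingredients. The first is Lin's theorem ${\rm MIP}^{\rm co}={\rm coRE}$ \cite{Lin}, which we use as a black box. It encodes one instance of the halting problem in one nonlocal game. The second is a method for merging infinitely many games into a single polynomial (Proposition \ref{p:sum}). This rests on Theorem \ref{t:higman}, which replaces an infinite system of relations between projections by a finite one. The replacement comes with explicit error bounds, and changes the ambient algebra only by a hyperfinite tensor factor. The latter property is what gives control over matrices.

Several ideas in the proof have earlier sources. Theorem \ref{t:higman} is an analog of Higman's theorem \cite{Hig} and its quantitative form \cite{BORS}. Our proof uses neither. It combines Post's encoding of computations \cite{Pos} with the device of generating relations by iterated endomorphisms (see \cite{Bar} for groups). From \cite{MSZ} we take the overall plan of penalizing the relations of a finitely presented algebra, the bookkeeping of errors by sizes of ideal membership certificates, and the use of projections whose traces are successively halved. Characterizations by computability in the style of Theorem \ref{t:main} are known in symbolic dynamics \cite{HM}.

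Among related results, approximate Positivstellens\"atze for von Neumann algebras are given in \cite{KS,KMV,KSV}, and an exact one for general states in place of traces in \cite{KMVW}. Explicit polynomials separating the two notions of trace positivity are constructed in \cite{WZ}; see also \cite{ALT}. For the non-normalized trace, undecidability is proved in \cite{ABDR,DS}. Sets of quantum correlations of fixed size can have undecidable membership \cite{FMS} and need not be semialgebraic \cite{GJL}, and the method of \cite{MSZ} is carried over to nonlocal games in \cite{FKM}. The completeness results of \cite{MNY,DM} concern a different problem, namely whether a game can be won with probability one.

\section{Trace polynomials and approximate solutions}

This section fixes the setting, proves the easy direction of Theorem \ref{t:main}, and collects estimates for projections that nearly satisfy given relations.

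All polynomials have rational coefficients. The free algebra $\free{x_1,\dots,x_g}$ carries the involution $*$ that reverses words, and $|p|$ denotes the sum of the absolute values of the coefficients of $p$. A {\bf trace polynomial} is a polynomial in $x_1,\dots,x_g$ and central symmetric symbols $\Tr(w)$. A {\bf tracial von Neumann algebra} is a von Neumann algebra $M$ with a faithful normal tracial state $\tau$. We write $\|A\|_s=\tau(|A|^s)^{1/s}$, and $\cR$ is the hyperfinite ${\rm II}_1$ factor. Trace polynomials are evaluated at tuples $X$ of self-adjoint elements of $M$ by sending $\Tr(w)$ to $\operatorname{Re}\tau(w(X))$. The usual embedding $\opm_n(\C)\subset\opm_{2n}(\R)$ shows that real symmetric and complex hermitian matrices define the same set $\Smat(f)$.

\subsection{Effectively closed sets}

We refer to \cite{Soa} for computability theory. We abbreviate ``computably enumerable'' to c.e., and write $\emptyset'$ for the halting problem. A set is c.e.\ relative to $\emptyset'$ if and only if it is $\Sigma^0_2$. The set $\Tot$ of indices of Turing machines that halt on every input is $\Pi^0_2$-complete under many-one reductions. A subset of $\R^d$ is {\bf effectively closed} (relative to $\emptyset'$) if its complement is the union of a family of open rational balls that is c.e.\ (relative to $\emptyset'$).

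\begin{prop}\label{p:nec}
For every pencil $f$, the set $\Smat(f)$ is effectively closed, and $\Svn(f)$ is effectively closed relative to $\emptyset'$. Positivity of a trace polynomial on all tracial von Neumann algebras is a $\Pi^0_2$ property.
\end{prop}

\begin{proof}
After replacing $f_i$ with $\Tr(zf_iz)$ for a new variable $z$, we may assume that the $f_i$ take scalar values. The complement of $\Smat(f)$ is the union of the sets $\{t\colon f_t(X)<0\}$ over tuples $X$ of rational symmetric matrices. This proves the first claim.

For $k\in\N$ let $T_k$ be the set of unital tracial linear functionals $\varphi$ on $\C\langle x_1,\dots,x_g\rangle$ such that
$$\varphi(p^*p)\ge0,\qquad \varphi\big(p^*(k^2-x_i^2)p\big)\ge0,\qquad |\varphi(w)|\le k^{\deg w}$$
for all $i$, all words $w$, and all $p$ with Gaussian rational coefficients. By the GNS construction, these are the distributions of self-adjoint tuples of norm at most $k$. For $t\in\Q^d$ let $A(t,k)$ be the statement that $f_t>-1/k$ on $T_k$. By compactness, $A(t,k)$ is true if and only if it follows from finitely many of the conditions defining $T_k$. Each such implication is decidable by Tarski's theorem, so $A(t,k)$ is a c.e.\ property. Positivity of $f_t$ means that $A(t,k)$ holds for all $k$, and is therefore $\Pi^0_2$.

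Compute an integer $c_k\ge1$ bounding the Euclidean norm of $(f_1,\dots,f_d)$ on $T_k$. If $A(t,k)$ fails, then the open ball with center $t$ and radius $1/(kc_k)$ misses $\Svn(f)$. These balls can be listed with the oracle $\emptyset'$. They cover the complement of $\Svn(f)$: if $s\notin\Svn(f)$, then $f_s<-1/k$ somewhere on $T_k$ for some $k$, so $A(t,k)$ fails for all rational $t$ near $s$.
\end{proof}

The same argument, with or without the tracial condition, shows that trace positivity and positivity in any finitely presented $*$-algebra over $\Q$ are $\Pi^0_2$ properties. Here and below, states and representations are bounded.

\begin{lem}\label{l:half}
Let $K\subset\R^d$ be compact and convex.
\begin{enumerate}[(a)]
\item If $K$ is effectively closed, then $K=\bigcap_n\{\ell_n\ge0\}$ for a computable sequence of affine functions $\ell_n$ with integer coefficients.
\item If $K$ is effectively closed relative to $\emptyset'$, then there are computable sequences of such functions $\ell_n$ and of Turing machines $e_n$ such that $K$ is the intersection of the sets $\{\ell_n\ge0\}$ for which $e_n$ does not halt.
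\end{enumerate}
\end{lem}

\begin{proof}
Let $I$ be the set of integer affine functions that are strictly positive on $K$. By separation, $K=\bigcap_{\ell\in I}\{\ell\ge0\}$. Fix a rational cube containing $K$. Then $\ell\in I$ if and only if the part of the cube where $\ell\le0$ is covered by finitely many of the listed balls. So $I$ is c.e.\ in case (a), and $\Sigma^0_2$ in case (b). In the latter case there is a computable family of machines $e(\ell,j)$ such that $\ell\in I$ if and only if $e(\ell,j)$ does not halt for some $j$. Now enumerate all pairs $(\ell,j)$.
\end{proof}

\subsection{Models and their defects}

Let $\Lambda\subset\free{x_1,\dots,x_N}$ be a finite set of relations. A {\bf solution} of $\Lambda$ in $M$ is a tuple of projections in $M$ at which all elements of $\Lambda$ vanish. To treat traces and tensor products together, we use the following notion of an approximate solution. A {\bf model} $(P,P',\psi)$ consists of two $N$-tuples of projections on a Hilbert space $\cH$ with $P_iP_j'=P_j'P_i$ for all $i,j$, and a unit vector $\psi\in\cH$. Its {\bf defect} $\eta\ge0$ is given by
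$$\eta^2=\sum_{\rho\in\Lambda}\|\rho(P)\psi\|^2+\sum_{i=1}^N\|(P_i-P_i')\psi\|^2.$$
Projections $P_1,\dots,P_N\in M$ determine a {\bf tracial model}: they act on $L^2(M)$ by left and right multiplication, and $\psi=1$. In this case $\eta^2=\sum_\rho\|\rho(P)\|_2^2$.

Suppose that operators $A_1,\dots,A_k$ commute with $B_1,\dots,B_k$, that all of them have norm at most $C$, and that $\|(A_i-B_i)\psi\|\le\ve$. Replacing $A_k\psi$ with $B_k\psi$, moving $B_k$ to the left, and repeating, we get
\begin{equation}\label{e:shuffle}
\|A_1\cdots A_k\psi-B_k\cdots B_1\psi\|\le kC^{k-1}\ve.
\end{equation}

A polynomial $p$ has {\bf size} at most $s$ if $\deg p\le s$ and $|p|\le2^s$. A {\bf derivation} of $p$ from $\Lambda$ of size at most $s$ is an identity $p=\sum_jc_j\mu_j\rho_j\nu_j$, where $\rho_j\in\Lambda$, the $\mu_j,\nu_j$ are words of length at most $s$, and $\sum_j|c_j|\le2^s$; cf.\ \cite[Definition 3.2]{MSZ}.

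\begin{lem}\label{l:der}
In a model with defect $\eta$, every polynomial $p$ satisfies
$$\|p(P)\psi-p^*(P')\psi\|\le|p|\deg(p)\,\eta.$$
If $p$ has a derivation of size at most $s$, then $\|p(P)\psi\|\le2^s(1+s\max_{\rho\in\Lambda}|\rho|)\eta$.
\end{lem}

\begin{proof}
The first claim follows from \eqref{e:shuffle}. It implies $\|(\mu\rho\nu)(P)\psi\|\le\|\nu^*(P')\rho(P)\psi\|+|\rho|s\eta$ for words $\mu,\nu$ of length at most $s$, which gives the second claim.
\end{proof}

We shall round a self-adjoint operator $H$ to its spectral projection $P=1_{[1/2,\infty)}(H)$. By functional calculus,
\begin{equation}\label{e:round}
\|(P-H)\xi\|\le2\|(H^2-H)\xi\|\qquad\text{for all vectors }\xi.
\end{equation}
If $P$ is any projection and $Z$ any self-adjoint element of a tracial von Neumann algebra, then expanding gives
\begin{equation}\label{e:newton}
\tau\big(3(P+Z)^2-2(P+Z)^3\big)=\tau(P)+\tau\big((3-6P)Z^2\big)-2\tau(Z^3).
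\end{equation}
There is no term linear in $Z$. For this reason the errors in traces below are of order $\eta^2$, and can be absorbed by a sum of squares.

\begin{lem}\label{l:add}
Let $P,Q,R$ be projections, $\psi$ a vector, and $\ve=\|(P-Q-R)\psi\|+\|QR\psi\|$. Then
$$\Big|\|P\psi\|-\sqrt{\|Q\psi\|^2+\|R\psi\|^2}\Big|\le2\ve.$$
If $P,Q,R\in M$ and $\psi=1\in L^2(M)$, then $|\tau(P)-\tau(Q)-\tau(R)|\le7\ve^2$.
\end{lem}

\begin{proof}
The vector $P\psi$ is within $\ve$ of the orthogonal sum $Q\psi+(1-Q)R\psi$, and $(1-Q)R\psi$ is within $\ve$ of $R\psi$. For the second claim apply \eqref{e:newton} to $Z=Q+R-P$, which has norm at most $2$. The left-hand side equals $\tau(Q)+\tau(R)-6\|QR\|_2^2$, and the right-hand side is within $7\|Z\|_2^2$ of $\tau(P)$.
\end{proof}

\subsection{Nonlocal games}

A {\bf game} $G$ consists of a finite set of questions, a set of answers $\{1,\dots,k\}$, a rational probability distribution on pairs of questions, and a set of losing quadruples $(q,q',a,b)$ with $(q,q')$ in the support of the distribution. A strategy consists of a unit vector $\xi$ and positive operators $A_{q,a}$, $B_{q',b}$ such that each $A_{q,a}$ commutes with each $B_{q',b}$, and $\sum_aA_{q,a}=\sum_bB_{q',b}=1$. It answers $(q,q')$ by $(a,b)$ with probability $\langle A_{q,a}B_{q',b}\xi,\xi\rangle$. Let $\val_{\rm co}(G)$ be the supremum of the winning probabilities. It does not change if only projections are allowed \cite{Fri}. Let $\val_{\rm fin}(G)$ be the supremum over strategies on finite-dimensional spaces. A {\bf perfect tracial strategy} is a family of projections $E_{q,a}$ in a tracial von Neumann algebra with $\sum_aE_{q,a}=1$ for all $q$, and $E_{q,a}E_{q',b}=0$ for all losing quadruples.

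\begin{thm}[Lin \cite{Lin}]\label{t:lin}
From a Turing machine $e$ one can compute a game $G_e$ with the following properties. If $e$ does not halt, then $G_e$ has a perfect tracial strategy. If $e$ halts, then $\val_{\rm co}(G_e)\le\frac12$.
\end{thm}

Lin's games are synchronous, and perfect synchronous strategies are tracial by \cite{PSSTW}; see also \cite[Section 3]{AM}. The set of $e$ with $\val_{\rm fin}(G_e)>\frac12$ is c.e.\ and consists of non-halting machines, so it cannot contain all of them. We may therefore fix a game $G_*$ that has a perfect tracial strategy and satisfies $\val_{\rm fin}(G_*)\le\frac12$.

To a game $G$ we attach variables $z$, $x_{q,a}$, $s_{q,a}$, and call $z$ the {\bf flag}. Let $\Lambda_G$ consist of the relations stating that all variables are idempotent, that
$$s_{q,0}=0,\qquad s_{q,a}=s_{q,a-1}+x_{q,a},\qquad s_{q,k}=z,\qquad x_{q,a}x_{q,b}=0\quad(a\ne b),$$
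and that $x_{q,a}x_{q',b}=0$ for losing quadruples. The zero tuple is a solution, and a perfect tracial strategy gives a solution with $z=1$.

\begin{lem}\label{l:game}
From $G$ one can compute an integer $c_G$ with the following property. Consider a model for $\Lambda_G$ on $\cH$ with defect $\eta$, and let $Z$ be the value of the flag in its first tuple. If $\val_{\rm co}(G)\le\frac12$, or if $\dim\cH<\infty$ and $\val_{\rm fin}(G)\le\frac12$, then $\|Z\psi\|\le c_G\eta$.
\end{lem}

\begin{proof}
We may assume $Z\psi\ne0$. For $1\le a\le k$ put
$$p_{q,a}=x_{q,a}(1-x_{q,a-1})\cdots(1-x_{q,1}),\qquad p_{q,0}=(1-x_{q,k})\cdots(1-x_{q,1}).$$
At any tuple of projections, $\sum_{a=0}^kp_{q,a}^*p_{q,a}=1$ by telescoping. So the values of $p_{q,a}^*p_{q,a}$ at $P$ and at $P'$, together with the vector $Z\psi/\|Z\psi\|$, form a strategy once the outcome $0$ is reported as some fixed answer. This strategy loses with probability at least $\frac12$. Hence
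$$\tfrac12\|Z\psi\|^2\le\sum\|p_{q,a}(P)\,Z\,p_{q',b}(P')\psi\|^2,$$
where the sum runs over the quadruples that are losing or have $ab=0$.

By Lemma \ref{l:der}, each of these vectors is within a computable multiple of $\eta$ of $(p_{q,a}zp_{q',b}^*)(P)\psi$. Modulo the ideal generated by $\Lambda_G$ we have $p_{q,a}\equiv p_{q,a}^*\equiv x_{q,a}\equiv x_{q,a}z$ for $a\ge1$, and $p_{q,0}\equiv p_{q,0}^*\equiv1-z$. Therefore every $p_{q,a}zp_{q',b}^*$ in the sum lies in this ideal. Derivations can be found by search, and Lemma \ref{l:der} then yields $c_G$.
\end{proof}

\section{Finite presentations of infinite systems}

Here we prove the embedding theorem (Theorem \ref{t:higman}) and use it to merge a computable sequence of games into one finite set of relations (Proposition \ref{p:sum}).

\subsection{A tracial Higman theorem}

Consider variables indexed by binary words $u\in\{0,1\}^*$, called their names. A {\bf succinct system} is a finite list of polynomials $\rho$, each in some number $r$ of variables and each equipped with a set $L_\rho\subseteq(\{0,1\}^*)^r$ that is decidable in polynomial time. A solution in $M$ is a family of projections $Q_u\in M$ such that
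$$\rho(Q_{u_1},\dots,Q_{u_r})=0\qquad\text{for all }\rho\text{ and }(u_1,\dots,u_r)\in L_\rho.$$

Two lemmas are needed. The first stores an infinite family of operators in a single one. The second is Post's classical reduction \cite{Pos}, with attention to lengths.

\begin{lem}\label{l:tree}
Let $\Sigma$ be a finite nonempty alphabet and $m=2|\Sigma|$. There are projections $E_\omega\in\cR$ for $\omega\in\Sigma^*$ with sum $1$, and contractions $V_{a,\alpha}\in\cR$ for $a\in\Sigma\sqcup\{\circ\}$ and $1\le\alpha\le m$ with $\sum_\alpha V_{a,\alpha}^*V_{a,\alpha}=1$, such that the following holds. For a bounded family $(Z_\omega)$ in $M$ write $[Z_\omega]=\sum_\omega E_\omega\otimes Z_\omega\in\cR\bar\otimes M$. Then
$$[Z_\omega]V_{a,\alpha}=V_{a,\alpha}[Z_{\omega a}]\quad(a\in\Sigma),\qquad [Z_\omega]V_{\circ,\alpha}=V_{\circ,\alpha}(1\otimes Z_\varnothing),$$
where $\varnothing$ is the empty word.
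\end{lem}

\begin{proof}
Choose orthogonal projections with $\tau(E_\omega)=\frac12m^{-|\omega|}$. These traces add up to $1$. Split each $E_\omega$ into $m$ projections of equal trace. For $a\in\Sigma$, let $V_{a,\alpha}$ be the sum over $\omega$ of partial isometries from the $\alpha$th piece of $E_\omega$ onto $E_{\omega a}$. Let $V_{\circ,1}$ and $V_{\circ,2}$ be partial isometries from $E_\varnothing$ and $1-E_\varnothing$ onto $E_\varnothing$, and let the other $V_{\circ,\alpha}$ be zero.
\end{proof}

\begin{lem}\label{l:post}
Let $L\subseteq(\{0,1\}^*)^r$ be decidable in polynomial time. There are finite alphabets $\Sigma,\Gamma$, a regular language $\mathcal E\subseteq\Sigma^*$, and monoid homomorphisms
$$\phi_1,\dots,\phi_r\colon\Sigma^*\to\{0,1\}^*,\qquad\lambda_1,\lambda_2\colon\Sigma^*\to\Gamma^*$$
sending each letter to a letter or to $\varnothing$, with the following property. Call $\omega$ a witness if $\omega\in\mathcal E$ and $\lambda_1(\omega)=\lambda_2(\omega)$. Then $(\phi_1(\omega),\dots,\phi_r(\omega))\in L$ for every witness $\omega$, and every tuple in $L$ arises from a witness whose length is polynomial in the length of the tuple.
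\end{lem}

\begin{proof}
Take a one-tape machine deciding $L$ in polynomial time, whose $r$ input words are written consecutively in disjoint copies of $\{0,1\}$. A row is a two-track word whose upper track is a configuration padded with blanks, whose lower track is the next configuration, and which ends with a separator on both tracks. Let $\mathcal E$ consist of the concatenations of rows in which the first upper track is initial, the last lower track is accepting, and the letters of the first and last rows are marked as such. These conditions can be checked by a finite automaton. Let $\lambda_1$ read the upper track outside the first row, let $\lambda_2$ read the lower track outside the last row, and let $\phi_j$ read the $j$th input word from the first row. Witnesses are then exactly the records of accepting computations.
\end{proof}

\begin{thm}\label{t:higman}
Fix a succinct system and distinct names $o_1,\dots,o_d$. There are $N\ge d$, a finite set $\Lambda\subset\free{x_1,\dots,x_N}$, and a polynomial $\kappa$ such that the following hold.
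\begin{enumerate}[(a)]
\item For every solution $(Q_u)$ of the system in $M$ there is a solution $P$ of $\Lambda$ in $\cR\bar\otimes M$ with $P_i=1\otimes Q_{o_i}$ for $i\le d$.
\item Let $(P,P',\psi)$ be a model for $\Lambda$ with defect $\eta$. There are projections $Q_u$ and $Q_u'$ in the von Neumann algebras generated by $P$ and $P'$, respectively, such that $Q_{o_i}=P_i$ for $i\le d$, and
$$\|(Q_u-Q_u')\psi\|\le2^{\kappa(l)}\eta,\qquad\|\rho(Q_{u_1},\dots,Q_{u_r})\psi\|\le2^{\kappa(l)}\eta$$
whenever $(u_1,\dots,u_r)\in L_\rho$ and the names involved have length at most $l$.
\end{enumerate}
\end{thm}

\begin{proof}
We may assume that $|\rho|\le1$ for all $\rho$, and that the system contains the constraint $\frac12(Q_u^2-Q_u)=0$ for every $u$. At first we allow non-self-adjoint variables, to be evaluated at contractions. They are replaced with projections in Step 5.

\smallskip\noindent{\it Step 1: polynomials representing the $Q_u$.}
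Introduce a self-adjoint variable $x$ and variables $v_{a,\alpha}$ for $a\in\{0,1,\circ\}$ and $1\le\alpha\le4$. Let $\cF_0$ be the free $*$-algebra they generate. Put $\Psi_a(p)=\sum_\alpha v_{a,\alpha}^*pv_{a,\alpha}$, and let $\Psi_\varnothing$ be the identity map. For a name $u=a_1\cdots a_l$ define
$$h_u=\Psi_\circ\Psi_{a_l}\cdots\Psi_{a_1}(x)\in\cF_0.$$
This is a symmetric polynomial of size $O(l+1)$.

Given a solution $(Q_u)$ in $M$, apply Lemma \ref{l:tree} to the alphabet $\{0,1\}$. Evaluate $\cF_0$ in $M_1=\cR\bar\otimes M$ by $v_{a,\alpha}\mapsto V_{a,\alpha}$ and $x\mapsto[Q_{\omega^*}]$, where $\omega^*$ is $\omega$ reversed. Then every $\Psi_{a_l}\cdots\Psi_{a_1}(x)$ evaluates to a projection, and $h_u$ evaluates to $1\otimes Q_u$.

\smallskip\noindent{\it Step 2: the relations.}
The following is done for each $\rho$ separately, with its own new variables. Apply Lemma \ref{l:post} to $L_\rho$, identify $\Gamma$ with $\{1,\dots,B-1\}$, and fix a deterministic automaton for $\mathcal E$. Introduce variables
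$$y_1,\dots,y_r,\quad\gamma_1,\gamma_2,\quad s,\quad\pi_q\ \text{ for each state $q$ of the automaton},$$
called registers, and let $\cF$ be the algebra obtained by freely adjoining them to $\cF_0$. Define endomorphisms $\Phi_a$ of $\cF$ that fix $\cF_0$. For $a\in\Sigma$ let
\begin{gather*}
\Phi_a(y_j)=\Psi_{\phi_j(a)}(y_j),\qquad\Phi_a(s)=s/B,\qquad\Phi_a(\pi_q)=\sum_{q'\colon q'a=q}\pi_{q'},\\
\Phi_a(\gamma_i)=\begin{cases}\gamma_i&\text{if }\lambda_i(a)=\varnothing,\\ (\gamma_i+\lambda_i(a))/B&\text{otherwise.}\end{cases}
\end{gather*}
The endomorphism $\Phi_\circ$ sends $y_j$ to $x$, $\gamma_i$ to $0$, and $s$ to $1$. It sends $\pi_q$ to $1$ if $q$ is the initial state, and to $0$ otherwise. Put
$$F=s\,\rho\big(\Psi_\circ(y_1),\dots,\Psi_\circ(y_r)\big),\qquad J=\gamma_1-\gamma_2+2\sum_{q\text{ rejecting}}\pi_q.$$
With further variables $z$ and $w_{a,\alpha}$, where $a\in\Sigma\sqcup\{\circ\}$ and $1\le\alpha\le2|\Sigma|$, impose the finitely many relations
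\begin{equation}\label{e:rel}
\sum_\alpha w_{a,\alpha}^*w_{a,\alpha}=1,\qquad\zeta\,w_{a,\alpha}=w_{a,\alpha}\,\Phi_a(\zeta),\qquad F=zJ.
\end{equation}
Here $\zeta$ runs over the registers, the generators of $\cF_0$, and the adjoints of the latter.

For $\omega=a_1\cdots a_k\in\Sigma^*$ let $\Theta_\omega=\Phi_\circ\Phi_{a_1}\cdots\Phi_{a_k}\colon\cF\to\cF_0$, so that $\Theta_{\omega a}=\Theta_\omega\Phi_a$. Induction on $k$ gives
\begin{equation}\label{e:F}
\Theta_\omega(F)=B^{-k}\rho(h_{\phi_1(\omega)},\dots,h_{\phi_r(\omega)}).
\end{equation}
Likewise, $\Theta_\omega(\pi_q)\in\{0,1\}$ indicates whether $\omega$ leads to the state $q$. The number $\Theta_\omega(\gamma_i)\in[0,1)$ has base $B$ digits $\lambda_i(\omega)$ in reverse order. It is a multiple of $B^{-k}$, and it determines $\lambda_i(\omega)$ because the digits are nonzero. Hence $\Theta_\omega(J)$ is a scalar, and
\begin{equation}\label{e:J}
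\Theta_\omega(J)=0\ \text{ if $\omega$ is a witness},\qquad|\Theta_\omega(J)|\ge B^{-k}\ \text{ otherwise}.
\end{equation}

\smallskip\noindent{\it Step 3: solutions extend.}
Start with the evaluation of $\cF_0$ in $M_1$ from Step 1, and apply Lemma \ref{l:tree} to $\Sigma$ and $M_1$. Evaluate $p\in\cF$ as $[\Theta_\omega(p)]\in\cR\bar\otimes M_1$, and $w_{a,\alpha}$ as $V_{a,\alpha}$. Elements of $\cF_0$ keep their values, tensored with $1$, and the registers become contractions. The first two relations in \eqref{e:rel} hold by Lemma \ref{l:tree}.

Evaluate $z$ as $[Z_\omega]$, where $Z_\omega=0$ for witnesses and $Z_\omega=\Theta_\omega(F)/\Theta_\omega(J)$ otherwise. This is a contraction by \eqref{e:F} and \eqref{e:J}. If $\omega$ is a witness, then $\Theta_\omega(F)$ evaluates to zero because $(Q_u)$ is a solution. So $F=zJ$ holds as well.

\smallskip\noindent{\it Step 4: the constraints have short derivations.}
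Let $\omega=a_1\cdots a_k$ be a witness, and let $W$ range over the $2^{O(k)}$ words $w_{a_k,\alpha_k}\cdots w_{a_1,\alpha_1}w_{\circ,\alpha_0}$. Since $\Theta_\omega(J)=0$,
\begin{equation}\label{e:id}
\begin{split}
\Theta_\omega(F)={}&\Big(1-\sum_WW^*W\Big)\Theta_\omega(F)-\sum_WW^*\big(FW-W\Theta_\omega(F)\big)\\
&+\sum_WW^*(F-zJ)W+\sum_WW^*z\big(JW-W\Theta_\omega(J)\big).
\end{split}
\end{equation}
By telescoping, $1-\sum_WW^*W$ has a derivation from \eqref{e:rel} of size $O(k)$.

Let $p\in\{F,J\}$. Each $\Phi_a$ sends a register to a combination of words containing at most one register. Thus the words in $\Phi_{a_j}\cdots\Phi_{a_k}(p)$ contain a bounded number of registers. Each further application of a $\Phi_a$ then adds a bounded amount to the degree and multiplies $|\cdot|$ by a bounded factor. So all these polynomials have size $O(k)$. For any $\tilde p\in\cF$ of size $O(k)$, moving $w_{a,\alpha}$ to the left one letter at a time gives a derivation of $\tilde pw_{a,\alpha}-w_{a,\alpha}\Phi_a(\tilde p)$ of size $O(k)$. Adding up $k+1$ such moves, we obtain a derivation of $pW-W\Theta_\omega(p)$ of size $O(k)$.

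By \eqref{e:F}, \eqref{e:id} and Lemma \ref{l:post}, for every $(u_1,\dots,u_r)\in L_\rho$ the polynomial $\rho(h_{u_1},\dots,h_{u_r})$ has a derivation whose size is polynomial in $\max_j|u_j|$.

\smallskip\noindent{\it Step 5: passing to projections.}
For a contraction $Z$ consider the projections
$$e=\begin{pmatrix}1&0\\0&0\end{pmatrix},\quad e_1=\frac12\begin{pmatrix}1&1\\1&1\end{pmatrix},\quad e_2=\frac12\begin{pmatrix}1+\sqrt{1-ZZ^*}&Z\\Z^*&1-\sqrt{1-Z^*Z}\end{pmatrix}.$$
If $n=2ee_2(1-e)$, then $n(2e_1-1)+(2e_1-1)n=I_2\otimes Z$. Replace every variable other than $x$ with this polynomial in three new self-adjoint variables. Sizes of polynomials and derivations grow by at most a constant factor, and the $h_u$ remain symmetric. Finally add variables $x_1,\dots,x_d$ and the relations $x_i=h_{o_i}$. This defines $\Lambda$. Part (a) follows from Step 3, since $\opm_2(\C)\otimes\cR\bar\otimes\cR\cong\cR$.

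For (b), write $\approx$ for equality up to $2^{{\rm poly}(l)}\eta$. The operators $H_u=h_u(P)$ and $H_u'=h_u(P')$ are self-adjoint and have norm $2^{O(l+1)}$. Step 4 and Lemma \ref{l:der} give
$$H_u\psi\approx H_u'\psi,\qquad(H_u^2-H_u)\psi\approx0\approx(H_u'^2-H_u')\psi,\qquad\rho(H_{u_1},\dots,H_{u_r})\psi\approx0.$$
Set $Q_{o_i}=P_i$ and $Q_{o_i}'=P_i'$. For all other names, let $Q_u,Q_u'$ be the roundings of $H_u,H_u'$. By \eqref{e:round} and the relations $x_i=h_{o_i}$, we have $Q_u\psi\approx H_u\psi\approx Q_u'\psi$ for every $u$. Both $Q_u$ and $H_u$ commute with all $Q_v'$. So \eqref{e:shuffle} yields
$$\rho(Q_{u_1},\dots,Q_{u_r})\psi\approx\rho^*(Q_{u_1}',\dots,Q_{u_r}')\psi\approx\rho(H_{u_1},\dots,H_{u_r})\psi\approx0.\qedhere$$
\end{proof}

\subsection{Summing a sequence of games}

Fix a computable sequence $(b_n,\cG_n)_{n\in\N}$, where $b_n\in\Z_{\ge0}^d$ and $\cG_n$ is a finite, possibly empty, set of games. We say that $n$ is {\bf excluded} on a Hilbert space $\cH$ if some $G\in\cG_n$ has $\val_{\rm co}(G)\le\frac12$, or if $\dim\cH<\infty$ and some $G\in\cG_n$ has $\val_{\rm fin}(G)\le\frac12$.

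\begin{prop}\label{p:sum}
There are $N\ge d$, a finite set $\Lambda\subset\free{x_1,\dots,x_N}$, and $c>0$ such that the following hold.
\begin{enumerate}[(a)]
\item If every game in $\cG_n$ has a perfect tracial strategy, then $\Lambda$ has a solution $P$ in a tracial von Neumann algebra such that $(\tau(P_1),\dots,\tau(P_d))$ is a positive multiple of $b_n$. If $\cG_n=\emptyset$, then this algebra can be taken to be $\cR$.
\item For every model on $\cH$ with defect $\eta$ there are $\theta_n\ge0$, vanishing for all $n$ excluded on $\cH$, such that $y=\sum_n\theta_nb_n$ converges and
$$\big|\|P_i\psi\|-\sqrt{y_i}\big|\le c\eta\qquad(i\le d).$$
If the model is tracial, then also $|\tau(P_i)-y_i|\le c\eta^2$.
\end{enumerate}
\end{prop}

\begin{proof}
The $n$th block is the union of the sets $\Lambda_G$ for $G\in\cG_n$, in disjoint variables except for a common flag $Z_n$. Fix a Turing machine that prints, for $n=1,2,\dots$, a record containing $b_n$ in binary, the variables and relations of the $n$th block, and the constants $c_G$ for $G\in\cG_n$ in unary. It prints at most one symbol per step. Let $l_n$ be the time at which the $n$th record is complete. Then $l_n$ is strictly increasing and bounds the length of that record.

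For $i\le d$ and $k\in\N$ put $D_{i,k}=Z_n$ if $k=2^{l_n+1}-j$ and $2^j$ occurs in the binary expansion of $b_{n,i}$. In this case $j<l_n$, so $2^{l_n}<k\le2^{l_n+1}$, and $n$ is determined by $k$. In all other cases put $D_{i,k}=0$. With $\delta_n=2^{-2^{l_n+1}}$ we have, formally,
\begin{equation}\label{e:digits}
\sum_k2^{-k}D_{i,k}=\sum_n\delta_nb_{n,i}Z_n,\qquad\text{and}\qquad\delta_nb_{n,i}\le2^{-2^{l_n}}.
\end{equation}
Write $P=Q\oplus R$ for the two relations $P=Q+R$ and $QR=0$. Our system consists of all blocks, together with variables $T_{i,k},A_{i,k},B_{i,k},F_k$ and the relations
\begin{equation}\label{e:chain}
\begin{gathered}
T_{i,k}=A_{i,k}\oplus B_{i,k},\\
T_{i,k+1}=A_{i,k}\oplus S_kA_{i,k}S_k,\qquad D_{i,k}=B_{i,k}\oplus S_kB_{i,k}S_k,
\end{gathered}
\end{equation}
where $S_k=1-2F_k$.

Name each variable by its type and its indices in binary, giving the $j$th variable of the $n$th block the indices $(2^{l_n},j)$. The relations come in finitely many shapes. Whether a tuple of names is subject to a given shape can be decided after running the machine for as many steps as the names have digits. So the system is succinct. Let $\Lambda$ be given by Theorem \ref{t:higman}, with $o_i$ the name of $T_{i,1}$.

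\smallskip
(a) Solve the $n$th block with $Z_n=1$ in the tensor product of the algebras of the given strategies, and set all other blocks to zero. Then $D_{i,k}\in\{0,1\}$. In a further tensor factor $\cR=\bigotimes_k\opm_2(\C)$, let $R_k$ and $S_k$ be the matrices $\left(\begin{smallmatrix}1&0\\0&0\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$ in the $k$th position. The projections
$$T_{i,k}=\sum_{j\ge k}R_k\cdots R_{j-1}(1-R_j)D_{i,j},\quad A_{i,k}=R_kT_{i,k+1},\quad B_{i,k}=(1-R_k)D_{i,k}$$
satisfy \eqref{e:chain}, and $\tau(T_{i,1})=\delta_nb_{n,i}$ by \eqref{e:digits}. Now apply Theorem \ref{t:higman}(a).

\smallskip
(b) Denote the projections $Q_u$ from Theorem \ref{t:higman}(b) by the same symbols as the corresponding variables. Fix $i$ and drop it from the notation. Implied constants do not depend on the model.

The names in \eqref{e:chain} have length $O(\log(k+1))$. So the error in Theorem \ref{t:higman}(b) at level $k$ is at most $\beta_k\eta$, where $\beta_k=2^{{\rm poly}(\log(k+1))}$ grows more slowly than any exponential. With $S_k'=1-2F_k'$, the number $\|S_kA_kS_k\psi\|=\|A_kS_k\psi\|$ is within $2\beta_k\eta$ of $\|A_kS_k'\psi\|=\|A_k\psi\|$. The same holds for $B_k$. Three applications of Lemma \ref{l:add} give
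$$\|T_k\psi\|=\sqrt{\tfrac12\|T_{k+1}\psi\|^2+\tfrac12\|D_k\psi\|^2}+O(\beta_k\eta).$$
By the triangle inequality in $\R^2$, the numbers
$$\sigma_k=\Big(\sum_{j<k}2^{-j}\|D_j\psi\|^2+2^{1-k}\|T_k\psi\|^2\Big)^{1/2}$$
satisfy $|\sigma_k-\sigma_{k+1}|=O(2^{-k/2}\beta_k\eta)$. We have $\sigma_1=\|P_i\psi\|$, and by \eqref{e:digits} the squares $\sigma_k^2$ converge to $\tilde y_i=\sum_n\delta_nb_{n,i}\|Z_n\psi\|^2$. Summing over $k$ gives
$$\|P_i\psi\|=\sqrt{\tilde y_i}+O(\eta).$$
In a tracial model, Lemma \ref{l:add} gives $\tau(T_k)=\frac12\tau(T_{k+1})+\frac12\tau(D_k)+O(\beta_k^2\eta^2)$. Multiplying by $2^{1-k}$ and summing, we get $\tau(P_i)=\tilde y_i+O(\eta^2)$.

It remains to discard the excluded indices. The $n$th block has at most $l_n$ variables and relations, its names have length $O(l_n)$, and its constants $c_G$ are at most $l_n$. If $n$ is excluded, then Lemma \ref{l:game} gives $\|Z_n\psi\|\le2^{{\rm poly}(l_n)}\eta$. By \eqref{e:digits}, the excluded indices contribute at most
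$$\sum_n2^{-2^{l_n}}2^{{\rm poly}(l_n)}\eta^2=O(\eta^2)$$
to $\tilde y_i$. So we can take $\theta_n=0$ for excluded $n$, and $\theta_n=\delta_n\|Z_n\psi\|^2$ otherwise.
\end{proof}

\section{Universality and complexity of positivity}

We now prove Theorem \ref{t:main}, and then the two conjectures from \cite{MSZ}.

\subsection{Main result}

The last preparatory step trades $N$ projections for two self-adjoint variables with no norm constraint. It uses Naimark's dilation.

\begin{lem}\label{l:two}
Let $\Lambda\subset\free{x_1,\dots,x_N}$ be finite. There are symmetric $a_1,\dots,a_N,\Delta\in\free{x,y}$ without constant terms, where $\Delta$ is a sum of hermitian squares, and $c_1>0$ such that the following hold.
\begin{enumerate}[(a)]
\item For every solution $P$ of $\Lambda$ in $M$ there are positive contractions $X,Y\in\opm_{2N}(M)$ with $\Delta(X,Y)=0$ and $\tau(a_i(X,Y))=\frac1{2N}\tau(P_i)$.
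\item Let $X,Y\in M$ be self-adjoint and $\ve=\tau(\Delta(X,Y))$. There are projections $P_1,\dots,P_N\le E$ in $M$ such that
$$|\tau(a_i(X,Y))-\tau(P_i)|\le c_1\ve,\qquad\sum_{\rho\in\Lambda}\|\rho(P)\|_2^2\le c_1\ve.$$
Here $\rho(P)$ is evaluated in the algebra $EME$ with unit $E$, and the norm is that of $M$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\chi(x)=\prod_{j=0}^{2N}(x-\frac j{2N})$, and let $\chi_j$ be the Lagrange interpolation polynomials for its roots. Put
$$q_i=N\,y\chi_i(x)y,\qquad a_i=3q_i^2-2q_i^3\qquad(1\le i\le N).$$
For $\rho\in\Lambda$ let $\tilde\rho$ be obtained from $\rho$ by substituting $q_i$ for $x_i$ and $y$ for the unit. Let $k$ bound the degrees of all $q_i^2$ and $\tilde\rho$, and set
$$\Delta=\chi(x)^2+\chi(x)^{4k}+(y^2-y)^2+(y^2-y)^{4k}+\sum_i(q_i^2-q_i)^2+\sum_\rho\tilde\rho^*\tilde\rho.$$

(a) Let $\xi$ be the column $N^{-1/2}(P_1,\dots,P_N,1-P_1,\dots,1-P_N)^{\rm t}$, so that $\xi^*\xi=1$. Take $X=\operatorname{diag}(\frac1{2N},\frac2{2N},\dots,1)$ and $Y=\xi\xi^*$. Then $q_i(X,Y)=\xi P_i\xi^*$. The map $A\mapsto\xi A\xi^*$ is a $*$-homomorphism that sends $1$ to $Y$ and divides the trace by $2N$. The claim follows.

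(b) Use functional calculus to round $X$ to the nearest root of $\chi$, and $Y$ to the nearer of $0$ and $1$. Call the results $X_0$ and $E$. The differences $U=X-X_0$ and $V=Y-E$ satisfy $|U|\le O(1)|\chi(X)|$ and $|V|\le2|Y^2-Y|$. Hence $\tau(|U|^j)$ and $\tau(|V|^j)$ are $O(\ve)$ for $2\le j\le4k$.

Let $s\in\{2,3\}$. Consider a product of contractions and of $j$ factors from $\{U,V\}$, where $1\le j\le k$. By H\"older's inequality its $s$-norm is at most $\max(\|U\|_{sj},\|V\|_{sj})^j$. Expanding $p(X_0+U,E+V)$, we conclude that
\begin{equation}\label{e:holder}
\|p(X,Y)-p(X_0,E)\|_s^s=O(\ve)
\end{equation}
for every fixed $p$ of degree at most $k$.

The operators $H_i=q_i(X_0,E)$ lie in $EME$ and satisfy $0\le H_i\le N$. By \eqref{e:holder}, both $\|H_i^2-H_i\|_2^2$ and $\|\rho(H)\|_2^2$ are $O(\ve)$. Let $P_i\le E$ be the rounding of $H_i$. By \eqref{e:round} and boundedness, $\|H_i-P_i\|_s^s=O(\ve)$ for $s=2,3$. It follows that $\|\rho(P)\|_2^2=O(\ve)$. Finally, $Z=q_i(X,Y)-P_i$ satisfies $\|Z\|_2^2+\|Z\|_3^3=O(\ve)$, so \eqref{e:newton} gives the estimate for $a_i$.
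\end{proof}

\begin{thm}\label{t:main}
The following are equivalent for compact convex sets $K_1\subseteq K_2\subset\R^d$:
\begin{enumerate}[(i)]
\item $K_1=\Svn(f)$ and $K_2=\Smat(f)$ for a pencil $f$ of trace polynomials in any number of variables;
\item $K_1=\Svn(\Tr f)$ and $K_2=\Smat(\Tr f)$ for a pencil $f$ in $\free{x,y}$;
\item $K_2$ is effectively closed, and $K_1$ is effectively closed relative to the halting problem.
\end{enumerate}
In {\rm(ii)} one can arrange that $f_t(0,0)=0$, and that for every $t\notin K_1$ the trace of $f_t$ is negative at some pair of positive contractions.
\end{thm}

\begin{proof}
(ii)$\Rightarrow$(i) is clear, and (i)$\Rightarrow$(iii) is Proposition \ref{p:nec}.

(iii)$\Rightarrow$(ii) Interleave the sequences given by Lemma \ref{l:half}(a) for $K_2$ and by Lemma \ref{l:half}(b) for $K_1$, so that
$$K_2=\bigcap_{n\text{ odd}}\{\ell_n\ge0\},\qquad K_1=\bigcap_{\substack{n\text{ even}\\ e_n\text{ does not halt}}}\{\ell_n\ge0\}.$$
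Let $\cG_n=\emptyset$ for odd $n$, and $\cG_n=\{G_{e_n},G_*\}$ for even $n$. With $t_0=1$, write
$$\ell_n(t)=\sum_{i=0}^d(b_{n,i}^+-b_{n,i}^-)t_i,\qquad b_n=(b_n^+,b_n^-)\in\Z_{\ge0}^{2d+2},$$
by taking positive and negative parts of the coefficients. Apply Proposition \ref{p:sum} to $(b_n,\cG_n)_n$, and Lemma \ref{l:two} to the resulting set $\Lambda$. Denote the first $2d+2$ polynomials $a_j$ by $a_i^\pm$, in accordance with the coordinates of $b_n$. Define
$$f_t=\sum_{i=0}^dt_i(a_i^+-a_i^-)+C\Delta,$$
where $C\in\N$ satisfies $C\ge2c_1(1+c)\sum_{i=0}^d|t_i|$ for all $t\in K_2$.

Let $t\in K_2$, and let $X,Y\in M$ be self-adjoint. Take $\ve$, $E$ and $P$ from Lemma \ref{l:two}(b). If $E\ne0$, then $P$ is a tracial model in $EME$, with its normalized trace, and $\eta^2\le c_1\ve/\tau(E)$. Let $\theta_n$ be given by Proposition \ref{p:sum}(b). If $E=0$, put $\theta_n=0$. In both cases
$$\Big|\tau(a_i^\pm(X,Y))-\tau(E)\sum_n\theta_nb_{n,i}^\pm\Big|\le c_1(1+c)\ve.$$
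By the choice of $C$,
\begin{equation}\label{e:lower}
\tau(f_t(X,Y))\ge\tau(E)\sum_n\theta_n\ell_n(t).
\end{equation}
The odd terms in this sum are nonnegative. If $M$ is a matrix algebra, then every even $n$ is excluded because of $G_*$. Thus $K_2\subseteq\Smat(\Tr f)$. For arbitrary $M$, an even $n$ is excluded whenever $e_n$ halts. So all terms in \eqref{e:lower} are nonnegative if $t\in K_1$, and $K_1\subseteq\Svn(\Tr f)$.

If $t\notin K_1$, choose an even $n$ such that $\ell_n(t)<0$ and $e_n$ does not halt. Both games in $\cG_n$ have perfect tracial strategies. Proposition \ref{p:sum}(a) and Lemma \ref{l:two}(a) give positive contractions $X,Y$ at which the trace of $f_t$ is a positive multiple of $\ell_n(t)$. Hence $t\notin\Svn(\Tr f)$.

If $t\notin K_2$, the same argument with an odd $n$ gives such a pair in $\opm_{2N}(\cR)\cong\cR$. Its conditional expectations onto an increasing sequence of matrix algebras generating $\cR$ are contractions that converge in $2$-norm. So the trace of $f_t$ is negative at some pair of hermitian matrices, and $t\notin\Smat(\Tr f)$.
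\end{proof}

\begin{rem}
When $K_1=K_2$, the even indices can be omitted, and the proof does not use Theorem \ref{t:lin}. When $K_1\ne K_2$, some deep input is unavoidable, since (ii) then refutes Connes' embedding conjecture. The degree of $f$ depends on the machines describing $K_1$ and $K_2$. We do not know the least degree at which the phenomena below occur.
\end{rem}

\subsection{Complexity of trace positivity}

The passage from convex sets to decision problems uses points on a parabola, which can be cut off independently of each other.

\begin{cor}\label{c:pi2}
There is a three-dimensional subspace of $\free{x,y}$ on which it is $\Pi^0_2$-complete to decide whether $\Tr(f)\ge0$ holds in all tracial von Neumann algebras.
\end{cor}

\begin{proof}
For $e\in\N$ let $t(e)=(2^{-e},4^{-e})$ and $\ell_e(t)=t_2-2^{1-e}t_1+\frac78\,4^{-e}$. Then $\ell_e(t(j))=(2^{-j}-2^{-e})^2-\frac18\,4^{-e}$ is negative if and only if $j=e$. Put
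$$K_2=[0,1]^2,\qquad K_1=\{t\in K_2\colon\ell_e(t)\ge0\text{ for all }e\notin\Tot\}.$$
The complement of $\Tot$ is c.e.\ relative to $\emptyset'$, so Theorem \ref{t:main} provides a pencil $f$ for this pair. The polynomial $f_{t(e)}$ is trace-positive on von Neumann algebras if and only if $e\in\Tot$. The upper bound is in Proposition \ref{p:nec}.
\end{proof}

All the polynomials $f_{t(e)}$ are trace-positive on matrices. So it is also $\Pi^0_2$-complete to decide whether a valid matrix trace inequality extends to von Neumann algebras.

Following \cite{MSZ}, let $\Q^*\langle z_1,\dots,z_n\rangle$ be the free $*$-algebra on $n$ non-self-adjoint generators, $\F_n$ the free group, and $\Z_m^{*n}$ the free product of $n$ cyclic groups of order $m$. The next corollary proves the tracial conjecture in \cite[Section 1]{MSZ} and determines the number of generators needed.

\begin{cor}\label{c:algebras}
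Trace positivity is $\Pi^0_2$-complete in $\Q^*\langle z_1,\dots,z_n\rangle$ for $n\ge1$, in $\Q\F_n$ for $n\ge2$, in $\Q\Z_2^{*n}$ for $n\ge3$, and in $\Q\Z_m^{*n}$ for $m\ge3$ and $n\ge2$. For smaller $n$ it is decidable.
\end{cor}

\begin{proof}
For smaller $n$ all irreducible representations have dimension at most $2$. Every trace is then an average of the normalized traces of such representations, and Tarski's theorem applies.

For hardness it suffices to treat the least $n$ in each family. For any symmetric $h_1,h_2$ in the algebra, $f_{t(e)}(h_1,h_2)$ is trace-positive when $e\in\Tot$. By the last sentence of Theorem \ref{t:main}, the converse holds provided that every pair $X,Y\in M$ of positive contractions is a value of $(h_1,h_2)$, up to a possibly non-unital embedding of $M$ into a matrix algebra over $M$ that scales the trace. Put $U_1=X+i\sqrt{1-X^2}$, $U_2=Y+i\sqrt{1-Y^2}$, and $Z=\frac14(X+i\sqrt Y)$.

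In $\Q^*\langle z\rangle$ take $h_1=2(z+z^*)$ and $h_2=-4(z-z^*)^2$, and evaluate at $z=Z$.

In $\Q\F_2$ take $h_j=\frac12(u_j+u_j^{-1})$, and evaluate the generators as $u_j=U_j$.

In $\Q\Z_2^{*3}$ take $h_j=\frac12(s_0s_j+s_js_0)$, and evaluate the generators as $s_0=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$ and $s_j=\left(\begin{smallmatrix}0&U_j\\U_j^*&0\end{smallmatrix}\right)$.

In $\Q\Z_m^{*2}$ with generators $a,b$, let $p=\frac1m\sum_kb^k$, and substitute $z=pap$ in the first choice of $h_1,h_2$. Let $\zeta=e^{2\pi i/m}$. Since $\|Z\|\le\frac12$ and $m\ge3$, the operators $E_k=\frac1m(1+\zeta^{-k}Z+\zeta^kZ^*)$ for $0\le k<m$ are positive and satisfy $\sum_kE_k=1$ and $\sum_k\zeta^kE_k=Z$. Let $\xi$ be the column of their square roots. For $a=\operatorname{diag}(\zeta^k)_k$ and $b=\xi\xi^*+\zeta(1-\xi\xi^*)$ we get $pap=\xi Z\xi^*$.
\end{proof}

\subsection{Tensor products and strict positivity}

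An element of a $*$-algebra is positive if its image in every $*$-representation on a Hilbert space is positive semidefinite. The following theorem contains the other conjecture in \cite[Section 1]{MSZ}.

\begin{thm}\label{t:tensor}
Let $\cA$ be $\free{x,y}$, or $\Q^*\langle z_1,\dots,z_n\rangle$ with $n\ge2$, or the rational group algebra of a finitely presented group containing $\F_2$. Then positivity in $\cA\otimes\cA$ is $\Pi^0_2$-complete, already on a fixed subspace of dimension at most four.
\end{thm}

\begin{proof}
The upper bound was noted after Proposition \ref{p:nec}. Let $n$ run over pairs $(e,j)$. Put $b_n=(1,16^e,256^e)$, and let $\cG_n$ consist of the game from Theorem \ref{t:lin} for the machine $e$ on input $j$. Take $N$ and $\Lambda$ from Proposition \ref{p:sum}. We first treat the algebra $\free{x_1,\dots,x_N}$. Let $\Delta$ be the sum of the hermitian squares $p^*p$, where $p$ runs over
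$$\rho\otimes1,\qquad x_i\otimes1-1\otimes x_i,\qquad(x_i^2-x_i)w\otimes1,\qquad1\otimes(x_i^2-x_i)$$
for $\rho\in\Lambda$, $i\le N$, and words $w$ of length at most $\max_\rho\deg\rho$.

Consider a representation, given by commuting self-adjoint tuples $X,X'$, and a unit vector $\psi$. Let $\ve=\langle\Delta\psi,\psi\rangle$, and let $P,P'$ be the roundings of $X,X'$. For a word $w$, the difference $w(X)-w(P)$ is a sum of terms $w_1(P)(X_i-P_i)w_2(X)$. So \eqref{e:round} shows that $(P,P',\psi)$ has defect $O(\sqrt\ve)$. Put $u_i=\|X_i\psi\|^2$. By Proposition \ref{p:sum}(b), there is an integer $C$, independent of the representation and of $\psi$, such that
$$u_i\le2y_i+C\ve,\qquad y_i\le2u_i+C\ve\qquad(i=1,2,3).$$

Suppose $e\in\Tot$. Then every pair $(e,j)$ is excluded. For $e'\ne e$ the number $r=16^{e'-e}$ satisfies $16r\le1+r^2$. Hence $16^{1-e}y_2\le y_1+256^{-e}y_3$, and
$$4\cdot16^{-e}u_2\le\tfrac12(y_1+256^{-e}y_3)+4C\ve\le u_1+256^{-e}u_3+5C\ve.$$
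This means that
$$g_e=(x_1^2-4\cdot16^{-e}x_2^2+256^{-e}x_3^2)\otimes1+5C\Delta$$
is positive. If $e\notin\Tot$, then Proposition \ref{p:sum}(a) gives a tracial model with $\ve=0$ and $(u_1,u_2,u_3)=\delta(1,16^e,256^e)$ for some $\delta>0$. There $\langle g_e\psi,\psi\rangle=-2\delta<0$.

Substituting symmetric elements of $\cA$ for the $x_i$ preserves positivity. It remains to choose them so that the negative value just found is retained.

For $\free{x,y}$ use the polynomials $q_i$ and the pair $X,Y$ from the proof of Lemma \ref{l:two}(a). Let $X,Y$ act on $L^2(\opm_{2N}(M))$ from the left and from the right. The subspace $\xi L^2(M)\xi^*$ is invariant under both actions of the $q_i$, and with the normalized vector $Y$ it is a copy of the tracial model.

For a group $\Gamma\supseteq\F_2$, choose free generators $\gamma_1,\dots,\gamma_N$ of a subgroup $\F_N$, and use $\frac12(\gamma_i+\gamma_i^{-1})$. The unitaries $P_i+\sqrt{-1}(1-P_i)$ and $P_i'+\sqrt{-1}(1-P_i')$ define a representation of $\F_N\times\F_N$ with the required real parts. It is contained in the restriction of the induced representation of $\Gamma\times\Gamma$.

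Finally, $\Q^*\langle z_1,\dots,z_n\rangle$ maps onto $\Q\F_2$, and symmetric elements have symmetric lifts.
\end{proof}

If the trace of a polynomial is at least $1$ on all self-adjoint contractions in tracial von Neumann algebras, then its nonnegativity there has a sum-of-squares certificate \cite{KS}. For global positivity, such a margin does not lower the complexity at all.

\begin{cor}\label{c:gap}
There is a computable sequence $F_e\in\free{x,y,z}$ of bounded degree with the following property. If $e\in\Tot$, then $\Tr(F_e)\ge1$ on all tracial von Neumann algebras. If $e\notin\Tot$, then $\Tr(F_e)$ is unbounded below on one of them.
\end{cor}

\begin{proof}
Write the image of $g_e$ in $\free{x,y}\otimes\free{x,y}$ as $\sum c_{u,w}\,u\otimes w$ with words $u,w$, and put $F_e=1+\sum c_{u,w}\,zuzw^*$. For self-adjoint $X,Y,Z\in M$ we have $\tau(F_e(X,Y,Z))=1+\langle g_eZ,Z\rangle$, where $g_e$ acts on $L^2(M)$ through left and right multiplication by $X,Y$. This is at least $1$ if $e\in\Tot$. Otherwise take $X,Y$ as in the proof of Theorem \ref{t:tensor}, and let $Z$ be a large multiple of $Y$.
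\end{proof}

\begin{rem}\label{r:cert}
Call a {\it Positivstellensatz} any scheme of finite certificates such that only trace-positive polynomials have one. Suppose that certificates can be checked by an algorithm with the oracle $\emptyset'$. This covers algebraic identities with unspecified real coefficients, by Tarski's theorem. It also allows side conditions asserting that given trace polynomials are, or are not, positive on matrices of all sizes. The certified polynomials then form a $\Sigma^0_2$ set, whereas $\Tot$ is not $\Sigma^0_2$. By Corollary \ref{c:pi2}, the scheme misses a trace-positive polynomial in two variables, of degree bounded independently of the scheme. By Corollary \ref{c:gap}, it also misses a polynomial in three variables whose trace is everywhere at least $1$. So a global criterion needs two alternating quantifiers, as in the criterion of \cite{KSV}, which asks for a certificate for every accuracy of approximation.
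\end{rem}

\end{document}
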